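\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\E{\mathbb{E}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cF{\mathcal{F}}
\newcommand\eps{\varepsilon}
\newcommand\bj{\mathbf{j}}

\begin{document}

\title[Pathwise L\'epingle inequalities]{Pathwise L\'epingle inequalities and the variation of multiparameter martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pathwise L\'epingle inequality for sequences of functions of several variables. From it we deduce L\'epingle's inequality, in the full range $r>2$, $1<p<\infty$, for martingales with \emph{any number of parameters} relative to commuting filtrations. We also obtain the jump inequality at the endpoint $r=2$, the same two estimates for ergodic averages over unrestricted rectangles, and regular versions of multiparameter martingales in continuous time.
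\end{abstract}

\maketitle

\section{Introduction}

L\'epingle's inequality \cite{Lep} states that the martingale $M_z=\E[f|\cF_z]$, $z\in\N$, satisfies
\begin{align}\label{Lep}
\Big\| \sup_{z^0\leq z^1\leq \ldots}\Big(\sum_k |M_{z^{k+1}}-M_{z^k}|^r\Big)^{1/r}\Big\|_p\leq C\|f\|_p \qquad \text{for } r>2,\ 1<p<\infty .
\end{align}
It is false for $r=2$, where its place is taken by the jump inequality \cite{PX,Bou}
\begin{align}\label{Jump}
\lambda\, \big\| N_\lambda(M)^{1/2}\big\|_p\leq C\|f\|_p \qquad \text{for } \lambda>0,\ 1<p<\infty ;
\end{align}
here $N_\lambda(M)$ is the largest number of pairs $u^1\leq v^1\leq u^2\leq v^2\leq\ldots$ such that $|M_{v^k}-M_{u^k}|>\lambda$. Since the work of Bourgain \cite{Bou}, these two estimates have been the basis of the variational inequalities of ergodic theory and harmonic analysis: see \cite{JKRW,JSW}.

Now let $z\in\N^d$, with the coordinatewise order, and let $M_z=\E^1_{z_1}\cdots\E^d_{z_d}f$, where the $\E^i_t$ are the conditional expectations of $d$ commuting filtrations.\footnote{This is condition (F4) of \cite{CW}. The basic example is a product of $d$ filtered spaces.} The maximal inequality for $M$ goes back to Cairoli \cite{Cai}, and it is natural to ask whether \eqref{Lep} and \eqref{Jump} hold as well. The closest results we are aware of fix part of the data in advance: the nested family of averaging sets in \cite{JRW}, and the points $z^k$ in the oscillation inequalities of \cite{MSW}, on which the quantitative theory of multiparameter ergodic averages has been built (see \cite{BMSW}). In \eqref{Lep} the whole monotone path may depend on $\omega$. To the best of our knowledge this inequality was not known for any finite $r$, even for two dyadic filtrations.

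Our main result is that \eqref{Lep} and \eqref{Jump} hold for every $d$, with no regularity assumption on the filtrations. In fact we prove more than \eqref{Lep}. If $M(R)$ denotes the $d$-fold increment of $M$ over the box $R$, then
\begin{align}\label{Boxes}
\Big\| \sup_{R_1,R_2,\ldots \text{ disjoint}}\Big(\sum_k |M(R_k)|^r\Big)^{1/r}\Big\|_p\leq C\|f\|_p \qquad \text{for } r>2,\ 1<p<\infty ,
\end{align}
where the supremum runs over all finite families of disjoint boxes. It is called controlled variation in \cite{FV}, and it dominates both the variation along monotone paths and the variation over grids. The range of $r$ is optimal already for $d=1$. We do not try to optimize the constants.

Cairoli's inequality follows by applying Doob's inequality to one parameter at a time. The variation cannot be treated in this way, because a martingale whose values are functions of bounded variation may have arbitrarily large variation in the two variables jointly.\footnote{\label{bisect}Let $x_t$ be the conditional distribution function of a uniform point among $2^T$ given ones, knowing its first $t$ binary digits. Each $x_t$ has total variation $1$. Yet at each time $t\geq 2$ the mass of some interval drops from $1/2$ to $0$, and these intervals are disjoint.} We use instead the method of Siorpaes \cite{Sio}, which builds on \cite{BS}. There Davis' inequality is written path by path, with a bounded integrand; it is applied to the path restarted at suitable passage times, and the results are integrated over all levels. Since the outcome holds for every path, it remains available when choices are made with knowledge of the future, or when the process is not a martingale. Along these lines we show that \emph{every} sequence $x_1,\ldots,x_T$ of functions of $d-1$ variables satisfies
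\begin{align}\label{PathIntro}
V_r(x)\leq C\big(x^*_T+\sqrt{[x]_T}\big)+(H\cdot x)_T .
\end{align}
On the left is the $r$-variation in all $d$ variables. On the right $H$ is predictable and bounded, while the running maximum and the quadratic variation are computed in a variation norm in the other $d-1$ variables. This gives \eqref{Boxes} by induction on $d$.

To construct $H$ we refine a grid as the $x_t$ are revealed, and hold positions in the boxes of the current grid. The way we split intervals was suggested by streaming algorithms for interval selection \cite{EHR,CP}. The dyadic decompositions are those of Rademacher and Menshov, and the normalization of the levels by the running maximum is reminiscent of \cite{ZK}.

We give two applications. The first concerns the averages of Dunford and Zygmund \cite{Dun,Zyg}
\begin{align}\label{Averages}
A_zf:=\frac{1}{z_1\cdots z_d}\sum_{k_1=0}^{z_1-1}\cdots\sum_{k_d=0}^{z_d-1} f\circ\theta_1^{k_1}\circ\cdots\circ\theta_d^{k_d},
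\end{align}
where $\theta_1,\ldots,\theta_d$ are commuting measure preserving maps. We show that they satisfy \eqref{Lep}, \eqref{Jump} and \eqref{Boxes}; for $d=1$ this is due to \cite{Bou,JKRW}.

The second concerns continuous time. For $d=2$, Bakry \cite{Bak1,Bak2} and Millet and Sucheston \cite{MS} constructed right continuous versions with limits along quadrants, under an $L\log L$ assumption. For $f\in L^p$ with $p>1$ we obtain such versions for every $d$, and their paths have finite $r$-variation.

The paper is arranged as follows. Section \ref{sec-Davis} contains the notation and the form of the pathwise Davis inequality that we need. In Section \ref{sec-Lepingle} we prove \eqref{PathIntro} and \eqref{Boxes}, and in Section \ref{sec-Jumps} we prove \eqref{Jump}. Ergodic averages are treated in Section \ref{sec-Ergodic}, and continuous time in Section \ref{sec-Continuous}.

\section{A pathwise Davis inequality for damped sums}
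\label{sec-Davis}

We begin with the notation. Let $\N:=\{1,2,\ldots\}$, and let $F$ be a function on a product of $d$ linearly ordered sets, real valued unless stated otherwise. We add to each factor a new least element $o$ (for $\N$ this is $0$), and set $F:=0$ at the points having a coordinate equal to $o$. A \emph{box} is a set $R=\prod_i(a_i,b_i]$, possibly empty, and $R_i:=(a_i,b_i]$ is its $i$-th \emph{side}. The increment $F(R)$ is the usual alternating sum of the values of $F$ at the $2^d$ corners. It is additive in $R$, so it extends to finite disjoint unions of boxes. We set
$$V_r(F):=\sup\Big(\sum_{R\in\mathcal R}|F(R)|^r\Big)^{1/r},$$
where $\mathcal R$ runs over the finite families of disjoint boxes. This is a norm, and $\sup|F|\leq V_r(F)$. We define $N_\lambda(F)$ as in the introduction, and let $N^i_\lambda(F)$ be the largest number of boxes $R$ with $|F(R)|>\lambda$ whose $i$-th sides are pairwise disjoint.

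If $u\leq v$, changing one coordinate at a time shows that $F(v)-F(u)$ is the sum of the increments over $d$ boxes, the $i$-th of which has $i$-th side $(u_i,v_i]$. Therefore
\begin{align}\label{chains}
\sup_{z^0\leq z^1\leq\ldots}\Big(\sum_k|F(z^{k+1})-F(z^k)|^r\Big)^{1/r}\leq d\,V_r(F),\qquad N_\lambda(F)\leq\sum_{i=1}^dN^i_{\lambda/d}(F).
\end{align}

On a probability space we are given filtrations $(\cF^i_t)_{t\in\N}$, $1\leq i\leq d$, whose conditional expectations satisfy $\E^i_s\E^j_t=\E^j_t\E^i_s$. We write $Mf$ for the random function $z\mapsto\E^1_{z_1}\cdots\E^d_{z_d}f$ on $\N^d$. Sequences start from $y_0:=0$, and $\Delta y_t:=y_t-y_{t-1}$; likewise $\E^i_0:=0$ and $\Delta^i_t:=\E^i_t-\E^i_{t-1}$. For a real sequence $[y]_t:=\sum_{u\leq t}(\Delta y_u)^2$. We let $0/0:=0$.

We will use two classical facts about finitely many real martingales $y^k$ relative to a single filtration. For $1<p,q<\infty$, with constants depending only on $p$ and $q$,
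\begin{align}
\Big\|\Big(\sum_k|y^k_n|^q\Big)^{1/q}\Big\|_p&\approx\Big\|\Big(\sum_k[y^k]_n^{q/2}\Big)^{1/q}\Big\|_p,\label{Burk}\\
\Big\|\Big(\sum_k\max_{t\leq n}|y^k_t|^2\Big)^{1/2}\Big\|_p&\leq C\,\Big\|\Big(\sum_k|y^k_n|^2\Big)^{1/2}\Big\|_p.\label{Doob}
\end{align}
These are the vector valued inequalities of Burkholder and of Doob: see \cite{RdF,VY} and \cite[Section 3.2]{HNVW}.

The next lemma is a variant of the second pathwise Davis inequality of \cite{BS,Sio}, with a similar integrand; for related inequalities in Hilbert space see \cite{RS}. What matters for us is that the sum may be shrunk after each step, in an arbitrary way.

\begin{lemma}\label{Davis}
Let $U_0=0$, and let $U_t,g_t$ be vectors in a real Hilbert space such that $|U_t|\leq|U_{t-1}+g_t|$ for $1\leq t\leq T$. Set
$$q_t:=\sum_{u\leq t}|g_u|^2,\qquad h_t:=\frac{U_{t-1}}{\sqrt{q_{t-1}+|U_{t-1}|^2}}.$$
Then $|h_t|\leq1$ and $|U_T|\leq4\sqrt{q_T}+\sum_{t\leq T}\langle h_t,g_t\rangle$.
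\end{lemma}

\begin{proof}
Let $F_t:=\sqrt{q_t+|U_t|^2}$, $a:=\sqrt{q_{t-1}}$ and $b:=|g_t|$. It is enough to show that
$$D:=F_t-F_{t-1}-\langle h_t,g_t\rangle\leq4\big(\sqrt{q_t}-\sqrt{q_{t-1}}\big)=\frac{4b^2}{a+\sqrt{a^2+b^2}},$$
and we may assume that $b>0$. By hypothesis $F_t^2\leq F_{t-1}^2+2F_{t-1}\langle h_t,g_t\rangle+2b^2$. If $b\leq2\sqrt2\,a$, the concavity of the square root gives $D\leq b^2/F_{t-1}\leq b^2/a$, while $a+\sqrt{a^2+b^2}\leq4a$. Otherwise we use $F_t\leq F_{t-1}+\sqrt2\,b$ to get $D\leq(1+\sqrt2)b\leq2\sqrt2\,b$, while $a+\sqrt{a^2+b^2}\leq\sqrt2\,b$.
\end{proof}

\section{Pathwise L\'epingle inequalities}
\label{sec-Lepingle}

Fix $m\geq1$ and $r\in(2,\infty)$, and define $\eta>0$ and $\rho\in(2,r)$ by
\begin{align}\label{eta}
\eta:=\frac1{2m+8}\Big(\frac12-\frac1r\Big)=\frac12-\frac1\rho .
\end{align}
Let $x_0=0,x_1,\ldots,x_T$ be real functions on $\Gamma:=\{1,\ldots,n\}^m$. We also regard $x$ as one function on $\{1,\ldots,T\}\times\Gamma$, so that $x((u,v]\times Q)=x_v(Q)-x_u(Q)$. Given linear functionals $H_t$, we set
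$$x^*_t:=\max_{u\leq t}V_\rho(x_u),\qquad[x]_t:=\sum_{u\leq t}V_\rho(\Delta x_u)^2,\qquad(H\cdot x)_t:=\sum_{u\leq t}H_u(\Delta x_u).$$

\begin{theorem}\label{Path}
There are a constant $C$, depending only on $m$ and $r$, and linear functionals $H_t$ on $\mathbb R^\Gamma$, which are Borel functions of $(x_1,\ldots,x_{t-1})$, such that $H_1=0$, $|H_t(a)|\leq C\,V_\rho(a)$ for all $a\in\mathbb R^\Gamma$, and for every sequence $x$
\begin{align}\label{eqPath}
V_r(x)\leq C\big(x^*_T+\sqrt{[x]_T}\big)+(H\cdot x)_T .
\end{align}
\end{theorem}

The example in footnote \ref{bisect} shows that the term $\sqrt{[x]_T}$ cannot be dropped. Because $H$ is bounded, \eqref{eqPath} can be applied to many martingales at once, and this is what makes the induction on $d$ work. Taking a single function in the next statement gives \eqref{Boxes}, and hence \eqref{Lep} by \eqref{chains}.

\begin{corollary}\label{MultiLep}
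For $d\geq1$, $r\in(2,\infty)$ and $1<p<\infty$ there is a constant $C=C(d,r,p)$ such that, for any $d$ commuting filtrations and finitely many $f_k\in L^p$,
$$\Big\|\Big(\sum_kV_r(Mf_k)^2\Big)^{1/2}\Big\|_p\leq C\,\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p .$$
\end{corollary}

We first deduce the corollary, and then turn to the theorem.

\begin{proof}[Proof of Corollary \ref{MultiLep}]
We argue by induction on $d$, for all $r$ simultaneously. By monotone convergence we may restrict $z$ to $\{1,\ldots,n\}^d$. Let $M'$ denote the martingale formed with the first $d-1$ filtrations. If $d=1$, we let $M'f$ be the function with value $f$ on a one point set; then $V_\rho(M'f)=|f|$, and the induction hypothesis is trivial.

Set $x^k_t:=M'\E^d_tf_k$, so that $V_r(x^k)=V_r(Mf_k)$. Since the filtrations commute, $(x^k_t)_{t\geq1}$ is an $(\cF^d_t)$-martingale. Hence so is the integral $Z^k:=H^k\cdot x^k$ given by Theorem \ref{Path}, and $[Z^k]\leq C[x^k]$. By Jensen's inequality $V_\rho(x^k_t)\leq\E^d_tV_\rho(x^k_n)$. We take the norm of $L^p(\ell^2_k)$ in \eqref{eqPath} with $T=n$, and apply \eqref{Doob} to the running maxima and \eqref{Burk} with $q=2$ to the $Z^k$. This gives
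\begin{align*}
\Big\|\Big(\sum_kV_r(Mf_k)^2\Big)^{1/2}\Big\|_p\leq{}& C\,\Big\|\Big(\sum_kV_\rho(M'\E^d_nf_k)^2\Big)^{1/2}\Big\|_p\\
&+C\,\Big\|\Big(\sum_{k}\sum_{t\leq n}V_\rho(M'\Delta^d_tf_k)^2\Big)^{1/2}\Big\|_p .
\end{align*}
As $\rho>2$, the induction hypothesis applies to the families $(\E^d_nf_k)_k$ and $(\Delta^d_tf_k)_{k,t}$. One more use of \eqref{Burk} with $q=2$ concludes the proof.
\end{proof}

The proof of Theorem \ref{Path} requires some vocabulary. A \emph{grid} $G$ consists of $m$ partitions of $\{1,\ldots,n\}$ into intervals, one for each direction; we call these intervals \emph{windows}. The trivial grid has one window in each direction. A \emph{$G$-box} is a box whose sides are unions of windows, and $Q^G$ is the largest $G$-box contained in the box $Q$.

Given $\lambda>0$, we say that $G$ is \emph{fine} for the function $a$ if $|a(Q)|\leq3\lambda$ whenever some side $Q_i$ lies in a window of direction $i$ having at least two points. Trimming the sides of $Q$ one after the other, we can write $Q\setminus Q^G$ as a disjoint union of at most $2m$ boxes, each having a side which is a proper subset of a window. So if $G$ is fine for $a$, then
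\begin{align}\label{round}
|a(Q)-a(Q^G)|\leq6m\lambda\qquad\text{for every box }Q.
\end{align}

If $G$ is not fine for $a$, there are a direction $i$, a window $W$ with at least two points, and a box $Q$ with $Q_i\subseteq W$ and $|a(Q)|>3\lambda$. We cut $Q$ into slices of thickness one in direction $i$, and \emph{split} $W$ as follows.\footnote{Whenever there is a choice we take the first possibility in some fixed enumeration. All the objects constructed below are then Borel functions of the data.}
\begin{enumerate}
\item Suppose that some slice $Q'$ has $|a(Q')|>\lambda$. We replace $W$ by the singleton $Q'_i$ and the at most two intervals forming $W\setminus Q'_i$. We \emph{mark} the singleton, and call $Q'$ its \emph{witness}.
\item Otherwise, let $Q'$ be the shortest union of initial slices with $|a(Q')|>\lambda$, and let $Q'':=Q\setminus Q'$. Then $|a(Q')|\leq2\lambda$, so $|a(Q'')|>\lambda$. We replace $W$ by two intervals, one containing $Q'_i$ and the other $Q''_i$. We mark both, with witnesses $Q'$ and $Q''$.
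\end{enumerate}
If $W$ was marked, its mark disappears with it. Each splitting strictly refines the grid, so finitely many of them produce a grid which is fine for $a$. The witness of a marked window $W$ is denoted by $Q_W$. The witnesses of the marked windows of direction $i$ have disjoint $i$-th sides.

\begin{lemma}\label{Count}
Start from the trivial grid and perform any sequence of splittings, possibly for different functions $a$. If $s_i$ of them are in direction $i$, then in that direction the resulting grid has at most $1+2s_i$ windows, of which at least $s_i/2$ are marked.
\end{lemma}

\begin{proof}
A splitting adds at most two windows. One of the first kind creates a marked singleton, which is never split, and it does not decrease the number of marked windows. One of the second kind increases this number. So there are at least as many marked windows as splittings of either kind.
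\end{proof}

\begin{proof}[Proof of Theorem \ref{Path}]
The letter $C$ denotes constants depending only on $m$ and $r$. We will often use that, by H\"older's inequality, any $\nu$ disjoint boxes $Q\subseteq\Gamma$ satisfy
\begin{align}\label{Holder}
\Big(\sum_Q|a(Q)|^2\Big)^{1/2}\leq\nu^\eta\,V_\rho(a).
\end{align}
A dyadic interval is a set of integers $[l2^b,(l+1)2^b)$ with $l,b\geq0$. Every finite interval of nonnegative integers is a disjoint union of dyadic ones, at most two of each length.

\textbf{Step 1: the grids at level $\lambda$.}
Fix $\lambda>0$. Let $\tau_0:=0$, and let $\tau_1$ be the first $t$ such that $|x_t(Q)|>\lambda$ for some box $Q$. We obtain $G_1$ by splitting the trivial grid until it is fine for $x_{\tau_1}$. For $j\geq1$, let $\tau_{j+1}$ be the first $t>\tau_j$ such that either $G_j$ is not fine for $x_t$, or
\begin{align}\label{moved}
|x_t(Q)-x_{\tau_j}(Q)|>\lambda\quad\text{for some $G_j$-box }Q.
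\end{align}
We obtain $G_{j+1}$ by splitting $G_j$ until it is fine for $x_{\tau_{j+1}}$. A time which does not occur by $T$ is set equal to $\infty$.

Let $J_t:=\max\{j:\tau_j\leq t\}$. For a box $Q$ write $Q^0:=\emptyset$ and $Q^j:=Q^{G_j}$, so that $Q^0\subseteq Q^1\subseteq\ldots\subseteq Q$. By \eqref{round} and the definition of $\tau_{j+1}$,
\begin{align}\label{approx}
|x_t(Q)-x_{\tau_j}(Q^j)|\leq7m\lambda\qquad\text{for every box $Q$, if } j=J_t .
\end{align}
Let $s_t$ be the number of splittings performed up to and including time $t$, and set
$$\kappa_t:=1+J_t+2s_t+x^*_t/\lambda,\qquad\ell_t:=1+\log_2\kappa_t .$$
Then $\kappa_t$ is nondecreasing, and it bounds the number of windows in each direction at time $t$. When $t=T$ we omit the subscript from $J,s,\kappa,\ell$.

\textbf{Step 2: predictable boxes.}
Number the windows of each direction of a grid $G$ consecutively, starting from $0$. A $G$-box is \emph{dyadic} if, in each direction, the numbers of its windows form a dyadic interval. The $m$ lengths of these intervals are its \emph{type}. Distinct dyadic boxes of the same type are disjoint. A grid constructed by time $t$ has at most $\ell_t^m$ types, and at most $\kappa_t^m$ boxes of each type. Every $G$-box is a disjoint union of dyadic ones, at most $2^m$ of each type.

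We now define a linear map $L_t$ from $\mathbb R^\Gamma$ to a fixed $\ell^2$ space. The coordinates of this space are the pairs $(D,Q)$, with $D\subseteq\N$ a dyadic interval and $Q$ a box, and the pairs $(i,W)$, with $i$ a direction and $W$ an interval. With $j:=J_{t-1}$, we let
\begin{align*}
(L_ta)(D,Q)&:=a(Q)&&\text{if $j\in D$ and $Q$ is a dyadic $G_{\min D}$-box},\\
(L_ta)(i,W)&:=a(Q_W)&&\text{if $j\geq1$ and $W$ is a marked window of $G_j$ in direction $i$},
\end{align*}
and we let all other coordinates be zero. Thus $L_t$ depends only on $x_1,\ldots,x_{t-1}$, and $L_t=0$ unless $x^*_{t-1}>\lambda$. Since $0\notin D$, the length of $D$ is at most $\min D$, so at most $\ell_{t-1}$ of the intervals $D$ contain $j$. Applying \eqref{Holder} to each $D$ and each type, and to the witnesses of each direction, we get
\begin{align}\label{normL}
|L_ta|^2\leq\big(\ell_{t-1}^{m+1}+m\big)\kappa_{t-1}^{2m\eta}\,V_\rho(a)^2\leq C\kappa_{t-1}^{(2m+1)\eta}\,V_\rho(a)^2 .
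\end{align}
Set $Y_t:=\sum_{u\leq t}L_u\Delta x_u$.

Call a box \emph{predictable} if it has the form
$$(\tau_j,\tau_{j'}\wedge T]\times Q=\{t\leq T:J_{t-1}\in[j,j')\}\times Q,$$
where $1\leq j<j'\leq J+1$ and $Q$ is a $G_j$-box. Divide $[j,j')$ into at most $2\ell$ dyadic intervals $D$. For each of them $Q$ is a $G_{\min D}$-box, which we divide into at most $(2\ell)^m$ dyadic boxes $Q'$. The increment of $x$ over the resulting piece is $Y_T(D,Q')$, and disjoint nonempty pieces correspond to distinct coordinates. By the Cauchy--Schwarz inequality, every family of disjoint predictable boxes $R$ therefore satisfies
\begin{align}\label{predictable}
\Big(\sum_R|x(R)|^2\Big)^{1/2}\leq E:=(2\ell)^{(m+1)/2}\,|Y_T| .
\end{align}

\textbf{Step 3: the integrand.}
We carry out Steps 1 and 2 for every $\lambda\in2^{\Z}$, indicating the level by a superscript. With $\gamma:=(m+1)\eta$, we define in the direct sum of the $\ell^2$ spaces
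$$U_t:=\big((\kappa^\lambda_t)^{-\gamma}\,Y^\lambda_t\big)_{\lambda},\qquad\Lambda_ta:=\big((\kappa^\lambda_{t-1})^{-\gamma}\,L^\lambda_ta\big)_{\lambda},\qquad g_t:=\Lambda_t\Delta x_t .$$
By \eqref{normL} and since $\kappa^\lambda_{t-1}\geq x^*_{t-1}/\lambda$,
$$|\Lambda_ta|^2\leq C\sum_{\lambda\in2^\Z,\ \lambda<x^*_{t-1}}(\lambda/x^*_{t-1})^\eta\,V_\rho(a)^2\leq C\,V_\rho(a)^2 .$$
Each $\kappa^\lambda$ is nondecreasing, so $|U_t|\leq|U_{t-1}+g_t|$, and Lemma \ref{Davis} gives
$$|U_T|\leq C\sqrt{[x]_T}+\sum_{t\leq T}\langle h_t,\Lambda_t\Delta x_t\rangle .$$
The functional $a\mapsto\langle h_t,\Lambda_ta\rangle$ depends only on $x_1,\ldots,x_{t-1}$, vanishes for $t=1$, and is bounded by $C\,V_\rho(a)$. So a constant multiple of it can serve as $H_t$, provided that
\begin{align}\label{goal}
V_r(x)\leq CB,\qquad\text{where } B:=x^*_T+|U_T| .
\end{align}
It remains to prove \eqref{goal}, and we may assume that $B>0$. The path is fixed from now on, so we are free to choose the level in terms of $B$. At every level, omitting the superscript again,
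\begin{align}\label{YB}
|Y_T|\leq\kappa^{(m+1)\eta}B,\qquad E\leq C\kappa^{(m+2)\eta}B .
\end{align}

\textbf{Step 4: if $\lambda\leq B$ then $\kappa\leq C(B/\lambda)^4$.}
Let $K_i\leq\kappa$ be the number of marked windows of direction $i$ at time $T$. If such a window $W$ was created at time $\tau_j$, then
$$\lambda<|x_{\tau_j}(Q_W)|=|x_T(Q_W)-Y_T(i,W)| .$$
These witnesses are disjoint, so \eqref{Holder} gives $\lambda\sqrt{K_i}\leq\kappa^\eta x^*_T+|Y_T|$.

Let $J'$ be the number of $j\in[1,J)$ for which \eqref{moved} holds at $t=\tau_{j+1}$. They provide $J'$ disjoint predictable boxes whose increments exceed $\lambda$ in absolute value, so $\lambda\sqrt{J'}\leq E$. For every other $j\in[1,J)$ a splitting occurs at time $\tau_{j+1}$, so $J\leq1+s+J'$. Finally $s\leq2\sum_iK_i$ by Lemma \ref{Count}. Combining these bounds with \eqref{YB},
$$\kappa\leq2+B/\lambda+3s+J'\leq C(B/\lambda)^2\kappa^{2(m+2)\eta}.$$
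The claim follows, since $2(m+2)\eta\leq1/2$ by \eqref{eta}.

\textbf{Step 5: arbitrary boxes.}
We show that any $\nu\geq1$ disjoint boxes $R\subseteq\{1,\ldots,T\}\times\Gamma$ satisfy
\begin{align}\label{nu}
\Big(\sum_R|x(R)|^2\Big)^{1/2}\leq C\nu^{(2m+7)\eta}B .
\end{align}
Choose $\lambda\in2^\Z$ with $B/2<\lambda\sqrt\nu\leq B$, so that $\kappa\leq C\nu^2$ by Step 4. We have $(Q^J)^j=Q^j$ for $j\leq J$. By \eqref{approx}, replacing $R=(u,v]\times Q$ by $(u,v]\times Q^J$ thus changes $x(R)$ by at most $C\lambda$. Next we divide each $Q^J$ into dyadic $G_J$-boxes, at most $2^m$ of each type. The left side of \eqref{nu} is then at most
\begin{align}\label{types}
CB+C\sum_{\text{types}}\Big(\sum_{P\in\mathcal P}|x(P)|^2\Big)^{1/2},
\end{align}
where $\mathcal P$ is the family of the nonempty pieces $P=(u,v]\times Q$ of the given type. It consists of at most $2^m\nu$ disjoint boxes, and their bases $Q$ are \emph{equal or disjoint}.

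For $P=(u,v]\times Q\in\mathcal P$ let $j:=J_u$, $j':=J_v$ and $S_P:=Q^{j'}\setminus Q^j$. By \eqref{approx}, $x(P)$ differs by at most $C\lambda$ from
\begin{align}\label{three}
x_{\tau_{j'}}(Q^{j'})-x_{\tau_j}(Q^j)=x\big((\tau_j,\tau_{j'}]\times Q^j\big)+x_T(S_P)-x\big((\tau_{j'},T]\times S_P\big).
\end{align}
Consider two pieces with the same base $Q$. Their time intervals are disjoint, say $v_1\leq u_2$, and then $j_1'\leq j_2$. So the intervals $(\tau_j,\tau_{j'}]$ are disjoint. The two sets $S_P$ are disjoint too, because the first lies in $Q^{j_2}$ and the second does not meet $Q^{j_2}$. Pieces with different bases have disjoint bases.

Consequently, as $P$ runs over $\mathcal P$, the boxes $(\tau_j,\tau_{j'}]\times Q^j$ are disjoint, and each is empty or predictable. The sets $S_P$ are disjoint as well. Each nonempty $S_P$ is the difference of two nested $G_{j'}$-boxes, hence a disjoint union of at most $2m$ $G_{j'}$-boxes. We can thus apply \eqref{predictable} to the first and third terms on the right of \eqref{three}, and \eqref{Holder} to the second, and obtain
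$$\Big(\sum_{P\in\mathcal P}|x(P)|^2\Big)^{1/2}\leq C\big(\lambda\sqrt\nu+E+\nu^\eta x^*_T\big)\leq C\nu^\eta\kappa^{(m+2)\eta}B .$$
There are at most $\ell^m\leq C\kappa^\eta$ types and $\kappa\leq C\nu^2$, so \eqref{types} yields \eqref{nu}.

To conclude, take any finite family of disjoint boxes, and let $a_1\geq a_2\geq\ldots$ be the absolute values of their increments. By \eqref{nu}, $a_\nu\leq CB\nu^{-1/2+(2m+7)\eta}$, and by \eqref{eta} the exponent equals $-1/r-\eta$. Hence $\sum_\nu a_\nu^r\leq CB^r$, which is \eqref{goal}.
\end{proof}

\section{Jumps along monotone paths}
\label{sec-Jumps}

The small powers of $\kappa$ lost in the previous section prevent it from reaching $r=2$. Along monotone paths they can be avoided, because it suffices to split in one direction and to follow only the witnesses. We do not know whether the same endpoint bound holds for the number of arbitrary disjoint boxes with increment larger than $\lambda$.

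\begin{theorem}\label{MultiJump}
For $d\geq1$ and $1<p<\infty$ there is a constant $C=C(d,p)$ with the following property. For any $d$ commuting filtrations, finitely many $f_k\in L^p$ with values in a Euclidean space, $\lambda>0$ and $1\leq i\leq d$,
$$\lambda\,\Big\|\Big(\sum_kN^i_\lambda(Mf_k)\Big)^{1/2}\Big\|_p\leq C\,\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p .$$
The same inequality holds with $N_\lambda$ in place of $N^i_\lambda$; in particular \eqref{Jump} holds.
\end{theorem}

\begin{proof}
By \eqref{chains} and symmetry it is enough to treat $N^1_\lambda$. We may restrict $z$ to $\{1,\ldots,n\}^d$ with $n\geq2$, and assume that $\|(\sum_k|f_k|^2)^{1/2}\|_p=1$. We argue by induction on $d$.

For $d=1$ we recall the usual argument. For $M=Mf_k$, let $\sigma_0:=0$ and let $\sigma_{j+1}$ be the first $t>\sigma_j$ with $|M_t-M_{\sigma_j}|>\lambda/2$. Every interval $(u,v]$ with $|M_v-M_u|>\lambda$ contains some $\sigma_j$, so
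$$\lambda^2N^1_\lambda(M)\leq4\sum_j|M_{\sigma_{j+1}\wedge n}-M_{\sigma_j\wedge n}|^2 .$$
The terms on the right are final values of martingales whose quadratic variations add up to that of $M$. We sum over $k$ and apply \eqref{Burk} twice with $q=2$, coordinate by coordinate.

Let $d\geq2$. We fix $k$ for the moment, and let $x_t:=M'\E^d_tf_k$ as in the proof of Corollary \ref{MultiLep}. The splitting rule and Lemma \ref{Count} apply verbatim to vector valued functions. At each time $t=1,\ldots,n$ we split windows \emph{of direction $1$ only}, for the function $x_t$, as long as this is possible. Let $K\leq n$ be the final number of marked windows. There were at most $2K$ splittings, so at most $4K$ windows were ever marked, and there are at most $1+4K$ final windows.

If $|x((u,v]\times Q)|>6\lambda$, then $|x_t(Q)|>3\lambda$ for some $t$. So $Q_1$ does not lie in a final window with at least two points. This forces $K\geq1$, and it forces $Q_1$ to contain the right endpoint of a final window. Hence
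\begin{align}\label{NK}
N^1_{6\lambda}(Mf_k)\leq5K .
\end{align}

Choose $q\in(1,2)$ with $pq>2$, and let $\delta\in(0,1)$ be fixed later. If the marked window $W$ is created at time $t$, let $e_W$ be the unit vector in the direction of $x_t(Q_W)$. For every interval $W$ we define a real martingale $y^W$ as follows. We set $\Delta y^W_t:=\langle e_W,\Delta x_t(Q_W)\rangle$ if $W$ is a marked window at the end of time $t-1$ and $[y^W]_{t-1}\leq\delta^2\lambda^2$, and $\Delta y^W_t:=0$ otherwise.

Let $W$ be a final marked window. If $\sum_t|\Delta x_t(Q_W)|^2\leq\delta^2\lambda^2$, then $y^W$ is never stopped after the creation of $W$, so $|x_n(Q_W)|+|y^W_n|>\lambda$. Write $\tilde x$ for the vector valued function $(\Delta x_t)_{t\leq n}$, which is $M'$ applied to $(\Delta^d_tf_k)_{t\leq n}$. Since the final witnesses have disjoint first sides,
\begin{align}\label{K1}
K\leq N^1_{\delta\lambda}(\tilde x)+N^1_{\lambda/2}(x_n)+4\lambda^{-q}\sum_W|y^W_n|^q .
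\end{align}
The stopping rule gives $[y^W]_n^{1/2}\leq2\max(\delta\lambda,\max_t|\Delta y^W_t|)$. At each time the witnesses in use have disjoint first sides, so at most $N^1_\mu(\Delta x_t)$ of the numbers $|\Delta y^W_t|$ exceed $\mu$. Sorting those which exceed $\delta\lambda$ by size, we find
\begin{align}\label{K2}
\lambda^{-q}\sum_W[y^W]_n^{q/2}\leq16\,\delta^qK+16\sum_{j\geq0}2^{jq}\sum_{t\leq n}N^1_{2^j\delta\lambda}(\Delta x_t).
\end{align}

Now we restore the index $k$, and set $\beta:=\|(\sum_kK_k)^{1/2}\|_p<\infty$. Inequality \eqref{Burk}, with exponents $pq/2$ and $q$, gives
$$\Big\|\Big(\sum_{k,W}|y^{k,W}_n|^q\Big)^{1/2}\Big\|_p\leq C\,\Big\|\Big(\sum_{k,W}[y^{k,W}]_n^{q/2}\Big)^{1/2}\Big\|_p .$$
We sum \eqref{K1} and \eqref{K2} over $k$. To the three kinds of counting functions we apply the induction hypothesis, together with \eqref{Burk} for the exponents $p$ and $2$. With $C$ independent of $\delta$, we get
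$$\beta\leq\frac{C}{\delta\lambda}+C\delta^{q/2}\beta+C\sum_{j\geq0}\frac{2^{jq/2}}{2^j\delta\lambda}.$$
The series converges because $q<2$. Choosing $\delta$ so that $C\delta^{q/2}\leq1/2$ yields $\beta\leq C/\lambda$, and \eqref{NK} completes the induction.
\end{proof}

\section{Ergodic averages}
\label{sec-Ergodic}

As in the case of one parameter, we pass from martingales to averages by means of square functions. Mixed terms now appear, which are martingales in some parameters and square summable in the others. They are covered by the previous results, since these were stated for families $(f_k)$.

\begin{theorem}\label{Ergodic}
Let $\theta_1,\ldots,\theta_d$ be commuting measure preserving maps of a $\sigma$-finite measure space, and let $Af$ be the function $z\mapsto A_zf$ on $\N^d$ given by \eqref{Averages}. For $r\in(2,\infty)$, $1<p<\infty$ and $\lambda>0$,
$$\|V_r(Af)\|_p\leq C(d,r,p)\|f\|_p,\qquad\lambda\,\|N_\lambda(Af)^{1/2}\|_p\leq C(d,p)\|f\|_p .$$
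\end{theorem}

We need two known estimates in one variable, for which we refer to \cite{JKRW} and \cite{JRW}. On $\Z$ let $A_n\varphi(l):=\frac1n\sum_{k=0}^{n-1}\varphi(l+k)$, and let $E_k$ be the operator which averages over each interval $[l2^k,(l+1)2^k)$, $l\in\Z$. Then, for $1<p<\infty$ and every increasing sequence $(n_k)$,
\begin{align}\label{squares}
\Big\|\Big(\sum_k|A_{2^k}\varphi-E_k\varphi|^2\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum_k|A_{n_{k+1}}\varphi-A_{n_k}\varphi|^2\Big)^{1/2}\Big\|_p\leq C_p\|\varphi\|_p .
\end{align}

\begin{proof}[Proof of Theorem \ref{Ergodic}]
\textbf{Step 1: three properties of $V_r$ and $N_\lambda$.}
First, neither quantity increases if each variable is composed with a nondecreasing map, since such maps send disjoint boxes to disjoint boxes and monotone paths to monotone paths.

Second, on a finite index set, reversing the order of all the variables preserves $N_\lambda$ and changes $V_r$ by a factor of at most $2^d$. Indeed, group the boxes according to the set of directions in which their side starts at $o$. Two disjoint boxes of the same group are separated in one of the other directions. So the increments in one group are, up to sign, increments over disjoint boxes for the reversed order.

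Third, divide the variables into two groups $(\alpha,w)$, and let $F_\alpha:=F(\alpha,\cdot)$. Then\footnote{If there are no variables $w$, we read $V_r(F_\alpha)=|F_\alpha|$ and $N_\lambda(F_\alpha)=0$.}
\begin{align}\label{mixed}
V_r(F)^2\leq4^d\sum_\alpha V_r(F_\alpha)^2,\qquad\lambda^2N_\lambda(F)\leq\sum_\alpha\big(\lambda^2N_\lambda(F_\alpha)+4V_3(F_\alpha)^2\big).
\end{align}
For the first inequality, write $F(R\times Q)$ as the alternating sum of $F_\alpha(Q)$ over the corners $\alpha$ of $R$. Nonempty boxes $R$ which have the same corner in the same position overlap, so the corresponding boxes $Q$ are disjoint. For the second, the jumps during which $\alpha$ is constant are counted by $\sum_\alpha N_\lambda(F_\alpha)$. A jump from $\alpha$ to $\alpha'\neq\alpha$ requires $\lambda^2\leq2\sup|F_\alpha|^2+2\sup|F_{\alpha'}|^2$, and a monotone path enters and leaves each $\alpha$ at most once.

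\textbf{Step 2: a decomposition in one variable.}
For $j\geq0$ let $n^{(j)}$ be obtained from $n\in\N$ by keeping its $j+1$ leading binary digits and replacing the others by zeros. With $k(n):=\lfloor\log_2n\rfloor$ we have $A_n=\sum_{j\geq-1}B^j_n$, where
$$B^{-1}_n:=E_{k(n)},\qquad B^0_n:=A_{n^{(0)}}-E_{k(n)},\qquad B^j_n:=A_{n^{(j)}}-A_{n^{(j-1)}}\quad(j\geq1).$$
For $j\geq0$ the operator $B^j_n$ depends on $n$ only through the nondecreasing function $n^{(j)}$, whose range we call $I_j$. We claim that, for some $\eps=\eps(p)>0$,
\begin{align}\label{decay}
\Big\|\Big(\sum_{\alpha\in I_j}|B^j_\alpha\varphi|^2\Big)^{1/2}\Big\|_p\leq C2^{-\eps j}\|\varphi\|_p .
\end{align}
With $\eps=0$ this follows from \eqref{squares} for all $p\in(1,\infty)$, so by interpolation it is enough to treat $p=2$ and $j\geq1$. The multiplier $m_n(\xi)$ of $A_n$ satisfies $|m_n|\leq\pi/(n|\xi|)$ and $|m_{n+1}-m_n|\leq\min(|\xi|,2/n)$ for $|\xi|\leq\pi$. For each $k$, at most $2^j$ of the $\alpha\in I_j\cap[2^k,2^{k+1})$ have $B^j_\alpha\neq0$, and for these $B^j_\alpha=A_\alpha-A_{\alpha-2^{k-j}}$. So the sum of the squared moduli of the multipliers is at most
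$$C\sum_k2^j\min\big(2^{k-j}|\xi|,\,2^{-j},\,(2^k|\xi|)^{-1}\big)^2\leq C(j+1)2^{-j},$$
and Plancherel's theorem gives \eqref{decay}.

\textbf{Step 3: the shifts of $\Z^d$.}
Let $\varphi\in\ell^p(\Z^d)$ and restrict $z$ to $\{1,\ldots,2^b\}^d$. Applying Step 2 in each variable, we get
$$A_z\varphi=\sum_{\bj}F^{\bj}(z),\qquad F^{\bj}(z):=\big(B^{j_1}_{z_1}\otimes\cdots\otimes B^{j_d}_{z_d}\big)\varphi .$$
Fix $\bj$, and suppose for ease of notation that $j_i\geq0$ exactly for $i\leq e$. For $\alpha\in I_{j_1}\times\cdots\times I_{j_e}$ let $\varphi_\alpha$ be obtained by applying $B^{j_1}_{\alpha_1}\otimes\cdots\otimes B^{j_e}_{\alpha_e}$ to the first $e$ variables of $\varphi$. By the Khintchine--Kahane inequality \eqref{decay} extends to $\ell^2$-valued functions, so it can be iterated. With $|\bj|:=\sum_i|j_i|$, this gives
$$\Big\|\Big(\sum_\alpha|\varphi_\alpha|^2\Big)^{1/2}\Big\|_p\leq C2^{-\eps|\bj|}\|\varphi\|_p .$$
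In the remaining variables $F^{\bj}$ is obtained by applying $E_{k(z_i)}$ to $\varphi_\alpha$. On each dyadic cube of side $2^b$, the operators $E_b,\ldots,E_0$ in these variables are the conditional expectations of commuting filtrations. So Step 1, Corollary \ref{MultiLep} and Theorem \ref{MultiJump}, after summing $p$-th powers over the cubes, show that for all $\lambda>0$
$$\|V_r(F^{\bj})\|_p+\lambda\,\|N_\lambda(F^{\bj})^{1/2}\|_p\leq C2^{-\eps|\bj|}\|\varphi\|_p .$$
The bound on $V_r(A\varphi)$ follows from the triangle inequality. For the jumps take $\lambda_{\bj}:=c\lambda2^{-\eps|\bj|/2}$, with $c$ such that $\sum_{\bj}\lambda_{\bj}=\lambda$, and use $N_\lambda(A\varphi)\leq\sum_{\bj}N_{\lambda_{\bj}}(F^{\bj})$.

\textbf{Step 4: transference.}
Following \cite{Cal}, we apply Step 3 to the function equal to $f(\theta_1^{k_1}\cdots\theta_d^{k_d}\omega)$ for $k\in[0,L+2^b)^d$ and to zero elsewhere. On the left sides we keep only the points $k\in[0,L)^d$, where its averages agree with those of $f$. We integrate the $p$-th powers over $\omega$, divide by $L^d$, and let first $L$ and then $b$ tend to infinity.
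\end{proof}

\section{Continuous time}
\label{sec-Continuous}

Our constants do not depend on the number of time steps, so the estimates pass to continuous time. There they can replace the upcrossing inequality in the construction of regular versions.

\begin{corollary}
Let $(\cF^i_t)_{t\geq0}$, $1\leq i\leq d$, be commuting filtrations which satisfy the usual conditions, and let $f\in L^p$ with $1<p<\infty$. Then $M_z:=\E^1_{z_1}\cdots\E^d_{z_d}f$, $z\in[0,\infty)^d$, has a right continuous version $\tilde M$ which admits limits along all open orthants at every point. Moreover $\|V_r(\tilde M)\|_p\leq C(d,r,p)\|f\|_p$ for all $r\in(2,\infty)$.
\end{corollary}

\begin{proof}
Let $F$ be the restriction of $M$ to the rational points. Corollary \ref{MultiLep} and monotone convergence give $\|V_r(F)\|_p\leq C\|f\|_p$. We work on the event of full probability on which $V_3(F)<\infty$.

Let $F^i(a)$ be the function of the other variables obtained by setting $z_i=a$. Any value of $F^i(b)-F^i(a)$, with $a<b$, is the increment of $F$ over a box with $i$-th side $(a,b]$. So $F^i$ has finite $3$-variation in the supremum norm, and hence has one sided limits in that norm at every real point. Since
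$$|F(z)-F(z')|\leq\sum_i\|F^i(z_i)-F^i(z_i')\|_\infty ,$$
the function $F$ has limits along all open orthants.

Let $\tilde M_z$ be the limit of $F$ along the open orthant above $z$. This function is right continuous, and has the same limits as $F$ along open orthants. It is a version of $M$, because $\E^i_a\to\E^i_{z_i}$ strongly in $L^p$ as $a\downarrow z_i$. Finally, given finitely many disjoint boxes, we can approximate their real endpoints from above by rationals while preserving their order. This shows that $V_r(\tilde M)\leq V_r(F)$.
\end{proof}

\end{document}
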